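\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\zi}{\zeta_{\mathrm{in}}}
\newcommand{\wi}{w_{\mathrm{in}}}

\title{Scattering from infinity for wave maps into the sphere\\ with no limiting soliton profile}
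\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct future global wave maps from $\R^{1+2}$ to the round two-sphere for which soliton resolution with time independent profiles fails, even modulo all symmetries. The solutions have degree two, energy arbitrarily close to the least possible value $8\pi$, and any prescribed finite regularity. Up to a free wave they follow a prescribed slow path of harmonic maps. In one example a continuum of inequivalent harmonic maps occurs as the bubble along different sequences of times, and the bubble splits in two and recombines infinitely often. The solutions are obtained backwards from infinity, from a high order approximate solution whose radiation steers the bubble, and from weighted energy estimates for the remainder.
\end{abstract}

\section{Introduction}

In this paper we show that the soliton resolution conjecture for wave maps into the sphere, in its usual form with a fixed list of harmonic maps, is false outside of equivariant symmetry. We prescribe at infinity a slow motion through a family of harmonic maps, and construct a solution that performs this motion. The method comes from the work of Lindblad and Schlue \cite{LS} on the null condition. One subtracts an approximate solution of high order and estimates the remainder backwards in time, the direction in which strong weights have a favourable sign.

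The equation is
\begin{equation}\label{eq:wm}
\Box\phi=-(\pa^\mu\phi\cdot\pa_\mu\phi)\,\phi,\qquad \phi:\R^{1+2}\to\mathbb{S}^2\subset\R^3,\qquad \Box=-\pa_t^2+\triangle .
\end{equation}
Its conserved energy is $\frac12\|\pa\phi\|^2$, where $\pa=(\pa_t,\nabla)$ and $\|\cdot\|$ is the norm of $L^2(\R^2)$. We write $z=x_1+ix_2$, and denote by $\Pi(w)=(2w,1-|w|^2)/(1+|w|^2)\in\mathbb{C}\times\R$ the inverse stereographic projection. The maps
\begin{equation}
\cQ_s(x)=\Pi\Big(\frac{sz}{z^2-1}\Big),\qquad 0<s<\infty,
\end{equation}
are harmonic. They have degree two and energy $8\pi$, which is the minimum in this degree. We call $s$ the \emph{shape}. Our main result says that the shape can be prescribed as a function of time.

\begin{theorem}\label{thm:main}
Let $S:[1,\infty)\to(0,\infty)$ be smooth, and suppose that $S$, $1/S$, and each derivative of $S$ grow at most polynomially. Set $s(t)=S(\log\log t)$. For every integer $k\geq2$ and every $\varepsilon>0$ there are a wave map $\phi$ on some $[T_0,\infty)\times\R^2$ with $\pa\phi\in C([T_0,\infty);H^k)$, a solution of $\Box\psi=0$ with $\|\pa\psi\|\leq\varepsilon$, and a scale $\lambda(t)$ with $|\log\lambda|\leq1+|\log s|$, such that
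\begin{equation}\label{eq:main}
\|\nabla(\phi-\bQ-\psi)(t)\|+\|\pa_t(\phi-\psi)(t)\|+\|(\phi-\bQ)(t)\|_{L^\infty}\lesssim t^{-1/2},
\end{equation}
where $\bQ(t,x)=\cQ_{s(t)}(x/\lambda(t))$. The map $\phi$ has degree two and energy $8\pi+\frac12\|\pa\psi\|^2$.
\end{theorem}

If the shape oscillates over its whole range, then neither the profile nor the number of bubbles settles down:

\begin{cor}\label{cor:example}
Let $S(\sigma)=\sigma^{\sin\sigma}$. For each of the following choices of $P_n$ there are times $t_n\to\infty$ such that $\|\nabla(\phi(t_n)-P_n-\psi(t_n))\|\to0$. Here $s_n=s(t_n)$, $\lambda_n=\lambda(t_n)$.
\begin{enumerate}
\item[(a)] One bubble of any given shape $s_*\in(0,\infty)$: \ $P_n=\cQ_{s_*}(x/\lambda_n)$.
\item[(b)] Two bubbles side by side: \ $P_n=\sum_\pm\Pi\big(\frac{s_n\lambda_n}{2(z\pm\lambda_n)}\big)$, with $s_n\to0$.
\item[(c)] Two concentric bubbles: \ $P_n=\Pi(s_n\lambda_n/z)+\Pi(-s_nz/\lambda_n)$, with $s_n\to\infty$.
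\end{enumerate}
\end{cor}

We explain the consequence for soliton resolution in Section~\ref{sec:conj}, and describe the construction in Sections~\ref{sec:intro:approx} and~\ref{sec:intro:energy}.

\subsection{Relation to the soliton resolution conjecture}\label{sec:conj}

The conjecture predicts that a future global wave map of finite energy becomes the sum of a free wave and finitely many fixed harmonic maps, which move only by symmetries; see for instance the introduction of \cite{EM}. We allow it as much freedom as possible. Let us say that $\phi$ has a \emph{resolution with fixed profiles} if there are finite energy harmonic maps $\mathcal{P}_1,\dots,\mathcal{P}_J$ and a finite energy free wave $\tilde\psi$ such that
\begin{equation}\label{eq:res}
\Big\|\nabla\Big(\phi(t)-\sum_{j=1}^JO_j(t)\,\mathcal{P}_j\Big(\frac{M_j(t)(x-x_j(t))}{\lambda_j(t)}\Big)-\tilde\psi(t)\Big)\Big\|\to0\qquad(t\to\infty).
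\end{equation}
Here $O_j(t)\in O(3)$, the $M_j(t)$ lie in a compact subset of $GL(2,\R)$, which allows for rotations and Lorentz contractions, and $\lambda_i/\lambda_j+\lambda_j/\lambda_i+|x_i-x_j|/\lambda_i\to\infty$ for $i\neq j$.

For \emph{equivariant} maps such a resolution always exists, by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} in the corotational class and by Jendrej and Lawrie \cite{JL} in all classes. Without symmetry, Sterbenz and Tataru \cite{ST} extracted a bubble along a sequence of times, and Grinis \cite{G} decomposed the timelike part of the energy along a sequence. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} treated blow up at energies close to that of a map of degree one.

\begin{theorem}\label{thm:false}
The wave map of Corollary~\ref{cor:example} has no resolution with fixed profiles. The same holds in Theorem~\ref{thm:main} whenever $s(t)$ has no limit in $[0,\infty]$.
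\end{theorem}

The closest earlier result is that of Engelstein and Mendelson \cite{EM}. Following Topping's work on the harmonic map flow \cite{T}, they found non-unique bubbles for wave maps into a specially constructed smooth target. In Theorem~\ref{thm:false} the target is the round sphere, the bubbles are inequivalent under all symmetries, and their number changes.

\begin{remark}
Our results do not contradict a resolution along sequences of times, nor one in which the profiles and their number depend on $t$, as proved for the harmonic map flow in \cite{JLS}. They show that this freedom is necessary for wave maps. The motion is sustained by a slowly decaying tail in the data, and we make no claim about data that are constant outside a compact set.
\end{remark}

\subsection{Scattering with a slowly varying bubble}\label{sec:intro:approx}

We have $\bQ=\Pi(az/(z^2-c))$ with $a=s\lambda$, $c=\lambda^2$. A variation of $c$ is square integrable and a variation of $a$ is not. Thus $a$ cannot change in the slow motion approximation of Manton \cite{M} and Ward \cite{W}. It can however be moved by waves arriving from infinity, and for a slow motion these have finite energy. In \textbf{Section~\ref{sec:frame}} we determine $\lambda$ from $s$ so that no force is needed in the direction of $c$.

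In \textbf{Section~\ref{sec:inner}} we solve the equation to high order in $\la x\ra/t$, with no conditions at spatial infinity. In \textbf{Section~\ref{sec:outer}} we continue this expansion to the wave zone by an iteration. At each step we solve a wave equation from infinity, and then add a free wave which makes the correction vanish to high order on the axis $x=0$. The bubble therefore does not feel the corrections, and its motion never has to be adjusted. The sum of these free waves is the radiation. The main result here is \textbf{Proposition~\ref{prop:approx}}.

\subsection{The energy estimates from infinity}\label{sec:intro:energy}

Two backward estimates are proved in \textbf{Section~\ref{sec:energy}}. The first allows any powers of $t+r$ and $1+(t-r)_+$ as weights. It is a variant of the weighted estimates of \cite[Section 2.1]{LS}, and replaces their fractional Morawetz estimate as the source of exterior decay. Its pointwise consequences are given in \textbf{Section~\ref{sec:decay}}. The second, \textbf{Proposition~\ref{prop:lin}}, concerns the linearised equation. It loses only a factor $t^2$, although the operator has a kernel which changes with time. The reason is that there is a time derivative which commutes with the Cauchy--Riemann operator of $\bQ$. The approximate solution is accurate enough to absorb this loss, and we correct it to a true solution in \textbf{Section~\ref{sec:final}}.

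\subsection{Further relations to other work}

The alternation of elliptic corrections near a bubble with wave corrections away from it goes back to Krieger, Schlag and Tataru \cite{KST}. Pillai \cite{P1,P2} chose the radiation so as to produce a prescribed scale $\lambda(t)$ for equivariant maps, where the profile is necessarily fixed. Kadar \cite{K} used radiation to cancel the forces between solitons of the energy critical wave equation. The idea of steering a soliton by radiation is taken from these works. The factorisation of the linearised operator was used for equivariant maps in \cite{RS,RR}. For recent constructions of equivariant maps with many bubbles see \cite{HK,KP}.

\paragraph{Notation.}
We write $r=|x|$, $u=t-r$, $\tau=\log t$, $\sigma=\log\tau$, and always take $t$ large. The number $\delta>0$ is arbitrarily small, and $\sigma^C$ is some power of $\sigma$. Implicit constants may depend on $S$, $k$, $\delta$ and the number of derivatives. Until the parameter $R$ is fixed in Section~\ref{sec:outer} they do not depend on it, and they never depend on the final time $T$. We fix a smooth function $\theta$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$.

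\section{The equation in a moving frame}\label{sec:frame}

\subsection{The equation relative to a rational map}

For $\phi=\Pi(w)$ the equation \eqref{eq:wm} reads
\begin{equation}
\cE(w):=\Box w-\cG(w)=0,\qquad \cG(w)=\frac{2\bar w}{1+|w|^2}\,\pa^\mu w\,\pa_\mu w .
\end{equation}
Given $s(t),\lambda(t)>0$, let $a=s\lambda$, $c=\lambda^2$, and
\begin{equation}
p=az,\qquad q=z^2-c,\qquad\Lambda=|p|^2+|q|^2,\qquad U\zeta=\frac{\bar q\zeta+p}{q-\bar p\zeta}.
\end{equation}
Then $U$ is a rotation of the sphere which depends smoothly on $(t,x)$, and $\Pi(U0)=\bQ$. Its derivative in $\zeta$ is $U'(\zeta)=\Lambda/(q-\bar p\zeta)^2$. Set
\begin{equation}
A_\mu=\frac{\operatorname{Im}(\bar p\,\pa_\mu p+\bar q\,\pa_\mu q)}{\Lambda},\qquad b_\mu=\frac{q\,\pa_\mu p-p\,\pa_\mu q}{\Lambda},\qquad D_\mu=\pa_\mu-2iA_\mu .
\end{equation}
Since $p$ and $q$ are holomorphic in $z$, the operators $D_z,D_{\bar z}=\frac12(D_1\mp iD_2)$ and the spatial components of $b$ are
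\begin{equation}\label{eq:Dz}
D_zf=\Lambda\pa_z(\Lambda^{-1}f),\qquad D_{\bar z}f=\Lambda^{-1}\pa_{\bar z}(\Lambda f),\qquad b_1=-ib_2=\beta:=-a(z^2+c)/\Lambda .
\end{equation}
From $\pa_z\pa_{\bar z}\log\Lambda=|\beta|^2$ we get $[D_{\bar z},D_z]=-2|\beta|^2$, and hence
\begin{equation}\label{eq:L}
L:=4D_zD_{\bar z}=D_iD_i+4|\beta|^2 .
\end{equation}

\begin{lemma}\label{lem:frame}
Let $w=U\zeta$ and $\Theta_\mu=D_\mu\zeta+b_\mu+\bar b_\mu\zeta^2$. Then
\begin{equation}\label{eq:conv}
\pa_\mu w=U'(\zeta)\Theta_\mu,\qquad\cE(w)=U'(\zeta)\cW(\zeta),\qquad\cW(\zeta)=-D_tb_t+\cJ\zeta+\cN(\zeta,D\zeta),
\end{equation}
where
\begin{align}
\cJ\zeta&=-D_t^2\zeta+L\zeta-2|b_t|^2\zeta+2b_t^2\bar\zeta,\\
\cN&=-\zeta^2\,\overline{D_tb_t}+4\zeta\,\bar b^\mu D_\mu\zeta+2\zeta^3\,\bar b^\mu\bar b_\mu-2\bar\zeta\Big(\frac{\Theta^\mu\Theta_\mu}{1+|\zeta|^2}-b^\mu b_\mu\Big).\label{eq:N}
\end{align}
In particular $\Pi(U\zeta)$ is a wave map if $\cW(\zeta)=0$.
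\end{lemma}

\begin{proof}
For fixed $\zeta$ one computes $\pa_\mu(U\zeta)=U'(\zeta)(b_\mu-2iA_\mu\zeta+\bar b_\mu\zeta^2)$. This gives the first formula, and after a second differentiation
\[
\Box w=U'\big(D^\mu\Theta_\mu+2\zeta\bar b^\mu\Theta_\mu\big)+U''\Theta^\mu\Theta_\mu .
\]
As $U$ is an isometry, $U''-2\bar w(U')^2/(1+|w|^2)=-2\bar\zeta U'/(1+|\zeta|^2)$. Therefore
\[
\cW(\zeta)=D^\mu\Theta_\mu+2\zeta\bar b^\mu\Theta_\mu-\frac{2\bar\zeta\,\Theta^\mu\Theta_\mu}{1+|\zeta|^2}.
\]
Now insert the definition of $\Theta$ and use \eqref{eq:L}, together with $D_ib_i=2D_{\bar z}\beta=0$, $b_ib_i=0$, and $\bar b_ib_i=2|\beta|^2$. Near points where $w=\infty$ the same computation applies to $1/w$.
\end{proof}

\subsection{The choice of the scale}

From now on $s(t)$ is as in Theorem~\ref{thm:main}. Thus $s+1/s\lesssim\sigma^C$, and $|(t\pa_t)^js|\lesssim\sigma^C/\tau$ for $j\geq1$.

\begin{lemma}\label{lem:scale}
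There is a function $\lambda(t)$ with $|\log\lambda|\leq1+|\log s|$ and $|(t\pa_t)^j\log\lambda|\lesssim\sigma^C/\tau$ for $j\geq1$, such that
\begin{equation}\label{eq:orth}
\int_{\R^2}\bar z\,\Lambda^{-1}D_tb_t\,dx=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varrho=\log\lambda$, $y=z/\lambda$, and $\Lambda_s=|y^2-1|^2+s^2|y|^2$. Then $\Lambda=\lambda^4\Lambda_s$ and
\[
b_t=\dot s\,\frac{y(y^2-1)}{\Lambda_s}+s\dot\varrho\,\frac{y(y^2+1)}{\Lambda_s},\qquad A_t=2\dot\varrho\,\frac{\operatorname{Im}y^2}{\Lambda_s}.
\]
The integral \eqref{eq:orth} converges absolutely, and it is real by the symmetry $y\mapsto\bar y$. It vanishes if and only if $s(I_0+I_2)\ddot\varrho-(I_0-I_2)\ddot s$ equals a certain quadratic form in $(\dot s,\dot\varrho)$ whose coefficients depend only on $s$. Here
\[
I_0=\int|y|^2\Lambda_s^{-2}\,dy>0,\qquad I_2=\int|y|^2\operatorname{Re}(y^2)\,\Lambda_s^{-2}\,dy .
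\]
We have $I_2\geq0$, because $\Lambda_s(y)\leq\Lambda_s(iy)$ when $\operatorname{Re}y^2\geq0$. So $h(s)=(I_0-I_2)/(s(I_0+I_2))$ satisfies $|h|\leq1/s$. In terms of $P=\pa_\tau\varrho-h(s)\pa_\tau s$ the condition \eqref{eq:orth} becomes
\[
\pa_\tau P=P+\Gamma_s(\pa_\tau s,P),
\]
where $\Gamma_s$ is a quadratic form. The function $h$, the coefficients of $\Gamma_s$, and all their derivatives in $s$ are bounded by powers of $s+1/s$.

If $|P|\leq\tau^{-3/2}$ then $|\Gamma_s|\lesssim\sigma^C\tau^{-2}$ and $|\pa_P\Gamma_s|\lesssim\sigma^C\tau^{-1}$. Hence for large $\tau$ the map $P\mapsto-\int_\tau^\infty e^{\tau-\tau'}\Gamma_s\,d\tau'$ is a contraction on this set of functions. By the equation, its fixed point satisfies $|\pa_\tau^jP|\lesssim\tau^{-3/2}$ for all $j$. We take $\varrho=\int_1^{s}h(s')\,ds'-\int_\tau^\infty P\,d\tau'$.
\end{proof}

We fix this $\lambda$. Let us write $f\in\cS^{l,m}$ if for all $j$, $\alpha$ and $\delta>0$
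\begin{equation}\label{eq:symbol}
|(t\pa_t)^j\nabla^\alpha f|\lesssim\sigma^Ct^{-l}\la x\ra^{m+\delta-|\alpha|}.
\end{equation}
Since $a^{\pm1},c^{\pm1}\lesssim\sigma^C$ we have $\Lambda\gtrsim\sigma^{-C}\la x\ra^4$, and so
\begin{equation}\label{eq:coeff}
\begin{gathered}
\Lambda^{\pm1}\in\cS^{0,\pm4},\qquad A_i\in\cS^{0,-1},\qquad\beta\in\cS^{0,-2},\\
b_t\in\tau^{-1}\cS^{1,-1},\qquad A_t,\ \pa_t\log\Lambda\in\tau^{-1}\cS^{1,0}.
\end{gathered}
\end{equation}
For these functions \eqref{eq:symbol} even holds with $\delta=0$.

\section{Energy estimates}\label{sec:energy}

\subsection{Weighted energy estimates from infinity}

\begin{prop}\label{prop:weight}
Let $m=(t+r)^j(1+u_+)^K$ with $j,K\geq0$. If $V$ has compact support in $x$, then for $1\leq t_1\leq t_2$
\begin{equation}
\|m\,\pa V(t_1)\|\leq\|m\,\pa V(t_2)\|+\int_{t_1}^{t_2}\|m\,\Box V\|\,dt .
\end{equation}
\end{prop}

\begin{proof}
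The weight is locally Lipschitz and $\pa_tm\geq|\nabla m|$. Therefore
\[
\frac{d}{dt}\|m\,\pa V\|^2\geq\int\big(\pa_t(m^2)-|\nabla(m^2)|\big)|\pa V|^2-2m^2|\Box V||\pa_tV|\,dx\geq-2\|m\,\Box V\|\,\|m\,\pa V\| .\qedhere
\]
\end{proof}

\subsection{Energy estimates from infinity for the linearised equation}

Let $X\xi=\Lambda^{-1}\pa_t(\Lambda\xi)$. By \eqref{eq:Dz} this operator commutes with $D_{\bar z}$. We use the norm
\begin{equation}
\sN(t)^2=\|X\xi\|^2+4\|D_{\bar z}\xi\|^2+t^{-2}\|\xi\|^2 .
\end{equation}

\begin{prop}\label{prop:lin}
There is an absolute constant $\varepsilon_0\in(0,1)$ with the following property. Let $\cL\xi=\cJ\xi+B^\mu D_\mu\xi+C_1\xi+C_2\bar\xi$, where
\begin{equation}\label{eq:hyp}
|C_1|+|C_2|\leq\varepsilon_0t^{-2},\qquad|B|\leq\varepsilon_0t^{-1},\qquad\text{and}\quad|B|\leq\tau^{-1/4}t^{-2}\ \text{ for }r\leq t/8 .
\end{equation}
Then for large $t_1\leq t_2$ and $(\xi,\pa_t\xi)\in C([t_1,t_2];H^2\times H^1)$ we have
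\begin{equation}\label{eq:lin}
t_1^2\,\sN(t_1)\leq t_2^2\,\sN(t_2)+\int_{t_1}^{t_2}t^2\|\cL\xi\|\,dt .
\end{equation}
Moreover $\|\xi\|_{H^1}+\|\pa_t\xi\|\lesssim\sigma^Ct\,\sN$.
\end{prop}

\begin{proof}
We have $X=D_t+\gamma$ with $\gamma=\pa_t\log\Lambda+2iA_t$. By \eqref{eq:coeff}, $\gamma=o(t^{-1})$ and $|\pa_t\gamma|+|b_t|^2=o(t^{-2})$, uniformly in $x$. Hence
\[
\|\cJ\xi+X^2\xi-L\xi\|=o(t^{-1})\,\sN .
\]
For any $f$ we have $\frac{d}{dt}\|f\|^2=2\operatorname{Re}\la Xf,f\ra+o(t^{-1})\|f\|^2$. Since $X$ commutes with $D_{\bar z}$, whose adjoint is $-D_z$, it follows that
\[
\frac{d}{dt}\sN^2=2\operatorname{Re}\la X^2\xi-L\xi,X\xi\ra+2t^{-2}\operatorname{Re}\la X\xi,\xi\ra-2t^{-3}\|\xi\|^2+o(t^{-1})\sN^2 .
\]
The second and third terms together are at most $3\sN^2/t$ in absolute value. So
\begin{equation}\label{eq:Nprime}
|\sN'|\leq\big(\tfrac32+o(1)\big)\sN/t+\|\cJ\xi\| .
\end{equation}

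By \eqref{eq:L}, $\sum_i\|D_if\|^2=4\|D_{\bar z}f\|^2+4\|\beta f\|^2$. With $f=\xi$ this gives $\|D\xi\|\lesssim\sigma^Ct\,\sN$, and the last statement. With $f=(1-\theta(16r/t))\xi$, on whose support $|\beta|\lesssim\sigma^Ct^{-2}$, it shows that $\|D\xi\|_{L^2(r\geq t/8)}\leq C_0\sN$ for large $t$, with an absolute constant $C_0$. Thus by \eqref{eq:hyp}
\[
\|(\cL-\cJ)\xi\|\leq\big((C_0+1)\varepsilon_0+O(\sigma^C\tau^{-1/4})\big)\sN/t .
\]
If $\varepsilon_0$ is small then \eqref{eq:Nprime} gives $|\sN'|\leq2\sN/t+\|\cL\xi\|$, which implies \eqref{eq:lin}.
\end{proof}

\section{Decay estimates}\label{sec:decay}

Let $Z$ range over the translations, the rotation, the boosts and the scaling vector field, and set $|f|_n=\sum_{|I|\leq n}|Z^If|$. We use the following standard facts for $t\geq1$; see \cite[Chapter VI]{H}. First,
\begin{gather}
\la u\ra|\pa f|\lesssim|f|_1,\qquad(t+r)\la u\ra\,|\pa^\mu f\,\pa_\mu g|\lesssim|f|_1|g|_1,\label{eq:null}\\
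(t+r)^{1/2}\la u\ra^{1/2}|f(t,x)|\lesssim\big\||f(t,\cdot)|_2\big\| .\label{eq:KS}
\end{gather}
Second, each $Z$ commutes with $\Box$ up to a constant multiple of $\Box$, and acts on $\pa^\mu f\pa_\mu g$ by the product rule up to a constant multiple of this form. Third, for $r\leq t/2$ the quantity $|f|_n$ is comparable to $\sum_{|\alpha|\leq n}t^{|\alpha|}|\pa^\alpha f|$.

For $j,K\geq0$ we define classes of solutions and of sources by
\begin{align}
W\in\cA_n^{j,K}&:\quad W\in C^n,\quad|W|_n\lesssim(t+r)^{-1/2-j}\la u\ra^{-1/4}(1+u_+)^{-K},\\
F\in\cB_n^{j,K}&:\quad\big\|(t+r)^{3/4+j}(1+u_+)^K|F|_n\big\|\lesssim t^{-9/8}.
\end{align}
We call $W\in\cA_n^{0,K}$ \emph{flat} if $\pa^\alpha W(t,0)=0$ for $|\alpha|<n$. By Taylor's formula a flat function satisfies
\begin{equation}\label{eq:flat}
|\pa^\alpha W|\lesssim t^{-3/4-K}(r/t)^n\,r^{-|\alpha|},\qquad r\leq t/2,\quad|\alpha|\leq n .
\end{equation}

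\subsection{Decay estimates for solutions from infinity}

\begin{lemma}\label{lem:solve}
Let $F\in\cB_n^{j,K}$ on $t\geq R$, with $n\geq4$. Then $\Box V=F$ has a solution on $t\geq R$ with
\begin{equation}\label{eq:V}
|V|_{n-2}\lesssim(t+r)^{-3/4-j}(1+u_+)^{-K},\qquad\|\pa V\|\lesssim t^{-3/4}.
\end{equation}
In particular $V\in\cA_{n-2}^{j,K}$.
\end{lemma}

\begin{proof}
Let $V_T$ solve $\Box V_T=\theta(|(t,x)|/T)F$ and vanish for $t\geq2T$. The $Z$-derivatives of the cutoff are bounded uniformly in $T$. Proposition~\ref{prop:weight} with $m=(t+r)^{3/4+j}(1+u_+)^K$ gives $\|m\,\pa Z^IV_T\|\lesssim t^{-1/8}$ for $|I|\leq n$.

The weight $m$ is comparable to a smooth function $\tilde m$ with $|\tilde m|_2\lesssim m$. To get one, replace $t+r$ by $(t^2+r^2)^{1/2}$ and $u$ by $(t^2-r^2)/(t^2+r^2)^{1/2}$, and smooth the function $u_+$ at $0$. By \eqref{eq:KS} applied to $\tilde m\,\pa Z^IV_T$,
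\[
|\pa Z^IV_T|\lesssim m^{-1}(t+r)^{-1/2}\la u\ra^{-1/2},\qquad|I|\leq n-2 .
\]
We integrate this in time from $2T$. The first bound in \eqref{eq:V} follows because $u_+$ increases with $t$, and $\int_t^\infty(t'+r)^{-5/4-j}\la t'-r\ra^{-1/2}dt'\lesssim(t+r)^{-3/4-j}$. The same estimates for differences, and dominated convergence, show that $V_T$ converges as $T\to\infty$.
\end{proof}

\subsection{Free waves with prescribed behaviour on the axis}

\begin{lemma}\label{lem:control}
Let $V\in\cA_n^{0,K}$ on $t\geq R$, with $n\geq2$, and suppose that $\Box V=0$ near $x=0$. Then there is a free wave $H\in\cA_n^{0,K}$ such that $V+H$ is flat for $t\geq2R$. Moreover
\begin{equation}\label{eq:Hsmall}
|H|_n\lesssim R^{-1/8}(t+r)^{-1/2}\la u\ra^{-1/8},\qquad\|\pa H\|\lesssim R^{-1/8}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\leq l<n$ let $g_l(t)=\pa_z^lV(t,0)$ and $g_{-l}(t)=\pa_{\bar z}^lV(t,0)$. For $|l|<n$ let $G_l$ be the $|l|$-fold antiderivative of $-(-2)^{|l|}g_l$ which decays at infinity, multiplied by $1-\theta(t/R)$. Then $G_l(v)=0$ for $v\leq R$, and $|G_l^{(i)}(v)|\lesssim v^{-3/4-K-i}$ for $i\leq n$. With $e=(\cos\vartheta,\sin\vartheta)$ we define
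\[
H(t,x)=\frac1{2\pi}\int_0^{2\pi}G(t-e\cdot x,\vartheta)\,d\vartheta,\qquad G(v,\vartheta)=\sum_{|l|<n}G_l(v)e^{il\vartheta}.
\]
Then $\pa_z^lH(t,0)=(-\frac12)^lG_l^{(l)}(t)$ and $\pa_{\bar z}^lH(t,0)=(-\frac12)^lG_{-l}^{(l)}(t)$. So for $t\geq2R$ and $l<n$ the function $f=V+H$ satisfies $\pa_z^lf=\pa_{\bar z}^lf=0$ on the axis. The mixed derivatives vanish as well, because $4\pa_z\pa_{\bar z}f=\pa_t^2f$ near the axis. Thus $f$ is flat.

Each $ZH$ is an integral of the same form, in which $G$ is replaced by a combination of $G$, $\pa_vG$, $v\pa_vG$ and $\pa_\vartheta G$ with smooth coefficients depending on $\vartheta$. For the boosts this follows from $x-te=-ve+(e'\cdot x)e'$, where $v=t-e\cdot x$, and an integration by parts in $\vartheta$. It remains to use the bound
\[
\int_0^{2\pi}\la t-r\cos\vartheta\ra^{-\nu}\,d\vartheta\lesssim(t+r)^{-1/2}\la u\ra^{1/2-\nu}.
\]
It holds for $\nu>1/2$ if $u\geq0$, and for $1/2<\nu<1$ if $u<0$, as one sees from the substitution $v=r(1-\cos\vartheta)$. Taking $\nu=3/4+K$ and $\nu=3/4$ respectively, we get $H\in\cA_n^{0,K}$. On the support of $G$ we have $v^{-3/4}\leq R^{-1/8}v^{-5/8}$, so $\nu=5/8$ gives the first bound in \eqref{eq:Hsmall}. The second follows from the first and \eqref{eq:null}.
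\end{proof}

\section{The asymptotics near the bubble}\label{sec:inner}

In this section we solve $\cW(\zeta)=0$ to high order in $\la x\ra/t$. The main result is:

\begin{prop}\label{prop:inner}
For every $N\geq1$ there is a smooth function $\zi$ such that for $r\leq t$, and all $j$, $\alpha$,
\begin{align}
|(t\pa_t)^j\nabla^\alpha\zi|&\lesssim\sigma^C\tau^{-1}t^{-2}\la x\ra^{1+\delta-|\alpha|},\label{eq:zin}\\
|(t\pa_t)^j\nabla^\alpha\cW(\zi)|&\lesssim t^{\delta-3}(\la x\ra/t)^{2N-1}\la x\ra^{-|\alpha|}.\label{eq:zinerr}
\end{align}
\end{prop}

We invert $L$ by solving two Cauchy--Riemann equations, with the following standard lemma.

\begin{lemma}\label{lem:dbar}
Let $\nu\in\R\setminus\mathbb{Z}$ and $|\nabla^\alpha f|\lesssim\la x\ra^{\nu-1-|\alpha|}$ for all $\alpha$. Suppose that $\int z^jf\,dx=0$ for all integers $0\leq j<-\nu-1$. Then $\pa_{\bar z}g=f$ has a solution with $|\nabla^\alpha g|\lesssim\la x\ra^{\nu-|\alpha|}$. The map $f\mapsto g$ is linear, depends only on the integer part of $\nu$, and interchanges even and odd functions.
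\end{lemma}

\begin{proof}
Take
\[
g(z)=\frac1\pi\int\Big(\frac1{z-z'}+\big(1-\theta(|z'|)\big)\sum_{0\leq j<\nu}\frac{z^j}{z'^{\,j+1}}\Big)f(z')\,dx' .
\]
For $|z'|\geq2\la z\ra$ the kernel is $O(\la z\ra^l|z'|^{-l-1})$, where $l$ is the least nonnegative integer larger than $\nu$. This region therefore contributes $O(\la z\ra^\nu)$. So does the region $|z'|\leq2\la z\ra$ if $\nu>-1$. If $\nu<-1$ and $|z|\geq1$, we first subtract $\sum_{j<-\nu-1}z'^{\,j}z^{-j-1}$ from the kernel, which does not change $g$, and obtain the same bound. The derivatives are bounded by interior elliptic estimates on balls of radius $\la z\ra/2$.
\end{proof}

\begin{lemma}\label{lem:Linv}
Let $n\geq1$ and let $g\in\tau^{-1}\cS^{2n,2n-3}$ be odd in $x$. If $n=1$ assume that $\int\bar z\Lambda^{-1}g\,dx=0$. Then $L\zeta=g$ has an odd solution $\zeta\in\tau^{-1}\cS^{2n,2n-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Dz} we have to solve
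\[
\pa_zf=g/(4\Lambda),\qquad\pa_{\bar z}(\Lambda\zeta)=\Lambda^2f .
\]
For the first equation we use the conjugate of Lemma~\ref{lem:dbar} with $\nu=2n-6+\delta$. The moments $\int\bar z^j\Lambda^{-1}g\,dx$ must vanish for $j=0,1,2$ if $n=1$, and for $j=0$ if $n=2$. There is no condition if $n\geq3$. The even moments vanish because $g$ is odd, and the remaining one by assumption. The same holds for the time derivatives of $\Lambda^{-1}g$. Hence $f\in\tau^{-1}\cS^{2n,2n-6}$. For the second equation we use Lemma~\ref{lem:dbar} with $\nu=2n+3+\delta$, where there is no condition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
We look for $\zi=\zeta_1+\dots+\zeta_N$ with odd functions $\zeta_n\in\tau^{-1}\cS^{2n,2n-1}$. The expression $(1+|\zeta|^2)\cW(\zeta)$ is a polynomial in $\zeta$, $b$, their covariant derivatives, and the conjugates of these. It is odd when $\zeta$ is odd. Expand it into monomials, and give $\zeta_n$ the order $2n$, and $D_t$ and $b_t$ the order $1$. Time indices occur in pairs, so all orders are even. There is no term of order $0$.

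For a function in $\cS^{l,m}$ consider the number $l-m$. It equals $1$ for each $\zeta_n$ and $2$ for each $b_\mu$, it is raised by $1$ by each $D_\mu$, and it is additive in products. It is therefore at least $3$ for every monomial. Also, every monomial contains $b_t$ or some $\zeta_n$. So the terms of order $2n$ lie in $\tau^{-1}\cS^{2n,2n-3}$.

For $n\leq N$ the terms of order $2n$ add up to $L\zeta_n-g_n$, where $g_n$ depends only on $\zeta_1,\dots,\zeta_{n-1}$, and $g_1=D_tb_t$. By \eqref{eq:orth} and Lemma~\ref{lem:Linv} we can solve $L\zeta_n=g_n$ successively. What remains is a finite sum of terms in $\cS^{2n,2n-3}$ with $n>N$. For $r\leq t$ this gives \eqref{eq:zin} and \eqref{eq:zinerr}.
\end{proof}

For $t^{1/2}\leq r\leq t$ we set $\wi=U\zi$. By \eqref{eq:conv} we have in this region
\begin{equation}\label{eq:win}
|\pa^\alpha\wi|\lesssim t^\delta r^{-1-|\alpha|},\qquad|\pa^\alpha\cE(\wi)|\lesssim t^{\delta-3}(r/t)^{2N-1}r^{-|\alpha|}.
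\end{equation}

\section{Scattering in the wave zone}\label{sec:outer}

We now extend $\zi$ to a global approximate solution. Fix $k\geq2$ and $\varepsilon>0$, and let $M=2k+5$.

\begin{prop}\label{prop:approx}
For large $t$ there is a function $\zeta_*$ on all of $\R^2$ with the following properties.
\begin{enumerate}
\item[(i)] $\|\cW(\zeta_*)\|_{H^k}\lesssim t^{-2M}$.
\item[(ii)] $|\zeta_*|\lesssim t^{-1/2}$, and $|\nabla^\alpha\zeta_*|+|\nabla^\alpha D\zeta_*|\lesssim\sigma^C$ for $|\alpha|\leq k$. The linearisation $\cL$ of $\cW$ at $\zeta_*$ satisfies \eqref{eq:hyp}.
\item[(iii)] The map $\Phi=\Pi(U\zeta_*)$ tends to $\Pi(0)$ as $r\to\infty$, and $\pa\Phi$ is continuous in $t$ with values in $H^k$. It satisfies \eqref{eq:main} in place of $\phi$, for a free wave $\psi$ with $\|\pa\psi\|\leq\varepsilon$.
\end{enumerate}
\end{prop}

We use the cutoffs $\theta_0=\theta(r/t^{2/3})$ and $\chi=\theta(8r/t)$. Away from the bubble the solution will be $\chi\wi+W$, where $W$ approximately solves $\Box W=F(W)$ with
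\begin{equation}
F(W)=(1-\theta_0)\big(\cG(\chi\wi+W)-\Box(\chi\wi)\big).
\end{equation}

\subsection{Estimates for the nonlinear terms}

\begin{lemma}\label{lem:nonlin}
Let $8\leq n\leq2N-1$. Then $F(0)\in\cB_n^{0,0}$. Moreover, for $W,W'\in\cA_n^{0,0}$:
\begin{enumerate}
\item[(a)] If $W-W'\in\cA_n^{j,K}$, then $(1-\chi)(F(W)-F(W'))\in\cB_{n-1}^{j+1/8,K+1}$.
\item[(b)] If $W$, $W'$ are flat and $W-W'\in\cA_n^{0,K}$, then $F(W)-F(W')\in\cB_{n-4}^{0,K+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $F(0)$ is supported in $t^{2/3}\leq r\leq t/4$, and equals $-(1-\theta_0)\cE(\wi)$ for $r\leq t/8$. By \eqref{eq:win}, $|F(0)|_n\lesssim t^{\delta-3}$. Its weighted norm is thus $O(t^{\delta-5/4})$.

We have $\cG(w)=g(w)\pa^\mu w\pa_\mu w$ with $g$ smooth and $g(0)=0$. So each derivative of $F(W)-F(W')$ is a sum of terms with at least three factors, one of which comes from $W-W'$, while two are joined in a null form. For $r\geq t/8$ the function $\chi\wi$ obeys the bounds of $\cA_n^{0,0}$. There \eqref{eq:null} gives
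\begin{equation}\label{eq:cubic}
|F(W)-F(W')|_{n-1}\lesssim(t+r)^{-5/2-j}\la u\ra^{-7/4}(1+u_+)^{-K}.
\end{equation}
After multiplication by $(t+r)^{7/8+j}(1+u_+)^{K+1}$ this is at most a constant times $(t+r)^{-13/8}\la u\ra^{-3/4}$, whose $L^2$ norm is $O(t^{-9/8})$. This proves (a).

For (b) it remains to consider $t^{2/3}\leq r\leq t/8$. There $w=\wi+W$ satisfies $r^{|\alpha|}|\pa^\alpha w|\lesssim t^{-3/4}(t/r)\leq1$, and so does $\wi+W'$. Also $r^{|\alpha|}|\pa^\alpha\theta_0|\lesssim1$. Using \eqref{eq:flat} for $W-W'$ we obtain
\[
t^{|\alpha|}|\pa^\alpha(F(W)-F(W'))|\lesssim t^{-17/4-K}(r/t)^{n-4-|\alpha|},\qquad|\alpha|\leq n-4 .
\]
So \eqref{eq:cubic} holds here too, with $j=0$ and $n-4$ derivatives.
\end{proof}

\subsection{The higher order approximate solution}

Let $K=2M+2$ and $n=40K$, choose $N$ with $2N-1\geq n$, and let $R$ be large. The iteration has two stages.

\paragraph{Improving the interior decay.}
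Set $W_0=0$. For $0\leq i<K$ we define $W_{i+1}=W_i+V_i+H_i$ on $t\geq2^{i+1}R$ as follows. First, $V_i$ is given by Lemma~\ref{lem:solve} as a solution of
\[
\Box V_0=F(0),\qquad\Box V_i=F(W_i)-F(W_{i-1})\quad(i\geq1).
\]
These sources vanish near the axis. So Lemma~\ref{lem:control} provides a free wave $H_i$ for which $V_i+H_i$ is flat. By Lemma~\ref{lem:nonlin}(b) and induction, $V_i,H_i\in\cA^{0,i}_{n-6i-2}$ and $W_{i+1}$ is flat. In the end $W_K\in\cA_{34K}^{0,0}$ is flat, and
\[
\Box W_K=F(W_{K-1}),\qquad W_K-W_{K-1}\in\cA_{34K}^{0,K-1}.
\]

\paragraph{Improving the decay near the light cone.}
For $K\leq i<9K$ we set $W_{i+1}=W_i+V_i$, where $V_i$ is given by Lemma~\ref{lem:solve} as a solution of
\[
\Box V_i=(1-\chi)\big(F(W_i)-F(W_{i-1})\big).
\]
No more free waves are added. By Lemma~\ref{lem:nonlin}(a) each step costs three derivatives and gains $(t+r)^{-1/8}$, so that $V_i\in\cA_{10K}^{(i-K+1)/8,K}$.

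The final function $W=W_{9K}$ lies in $\cA_{10K}^{0,0}$ and satisfies
\[
\Box W-F(W)=\chi\big(F(W_{K-1})-F(W)\big)+(1-\chi)\big(F(W_{9K-1})-F(W)\big).
\]
The first term is supported in $r\leq t/4$, where $W-W_{K-1}$ and its derivatives are $O(t^{1/4-K})$. The second lies in $\cB_k^{K,0}$ by Lemma~\ref{lem:nonlin}(a). Therefore
\begin{equation}\label{eq:Werr}
\|\Box W-F(W)\|_{H^k}\lesssim t^{5/4-K}.
\end{equation}
Since $W_K$ is flat and $W-W_K\in\cA_{10K}^{0,K}$, \eqref{eq:flat} also gives
\begin{equation}\label{eq:Wcore}
|\pa^\alpha W|\lesssim t^{-K},\qquad r\leq2t^{2/3},\quad|\alpha|\leq k+2 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:approx}}

Set $\zeta_*=\zi$ for $r\leq t^{2/3}$. For $r\geq t^{2/3}$ set
\[
w_*=\chi\wi+(1-\theta_0)W,\qquad\zeta_*=U^{-1}w_*=\frac{q}{\bar q}\;\frac{w_*-p/q}{1+(\bar p/\bar q)\,w_*}.
\]
In this region $|w_*|+|p/q|\lesssim t^{-1/2}$, so $|U'(\zeta_*)|$ is comparable to $1$. The pointwise bounds on $\zeta_*$ and its derivatives in (ii) follow from \eqref{eq:coeff}, \eqref{eq:zin}, \eqref{eq:win} and $W\in\cA^{0,0}_{10K}$.

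\paragraph{The error.}
For $r\leq2t^{2/3}$, the derivatives of $\cW(\zeta_*)$ of order at most $k$ are $O(t^{-K})$ by \eqref{eq:zinerr} and \eqref{eq:Wcore}. For $r\geq2t^{2/3}$ we have $\cE(w_*)=\Box W-F(W)$, and we use \eqref{eq:conv} and \eqref{eq:Werr}. As $K=2M+2$, this proves (i).

\paragraph{The linearisation.}
By \eqref{eq:N} the operator $\cL$ has the form in Proposition~\ref{prop:lin}, with
\begin{gather*}
|B|\lesssim|\zeta_*|\big(|b|+|D\zeta_*|\big),\\
|C_1|+|C_2|\lesssim|\zeta_*||D_tb_t|+|b||D\zeta_*|+|\zeta_*|^2|b|^2+|D^\mu\zeta_*D_\mu\zeta_*| .
\end{gather*}
Everywhere $|D_tb_t|\lesssim t^{-2}$.

For $r\leq t/8$ we have $|b|\lesssim\sigma^C\la x\ra^{-2}$ and \eqref{eq:zin}. The difference $\zeta_*-\zi$ is supported in $r\geq t^{2/3}$, where $|b|\lesssim\sigma^Ct^{-4/3}$. It is $O(t^{-3/4})$, and its covariant derivative is $O(\sigma^Ct^{-17/12})$. It follows that $|B|+|C_1|+|C_2|\lesssim\tau^{-1/2}t^{-2}$ in this region.

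For $r\geq t/8$ and $t\geq2^KR$, the estimates \eqref{eq:V}, \eqref{eq:Hsmall} and \eqref{eq:win} give $|w_*|_1\lesssim R^{-1/8}(t+r)^{-1/2}$. Moreover $|p/q|\lesssim t^{\delta-1}$ and $|b|\lesssim t^{\delta-2}$. By \eqref{eq:conv}, $D_\mu\zeta_*=\pa_\mu w_*/U'(\zeta_*)+O(|b|)$. With the null form estimate \eqref{eq:null} we obtain
\[
|B|\lesssim R^{-1/4}t^{-1},\qquad|C_1|+|C_2|\lesssim R^{-1/4}t^{-2}+t^{\delta-5/2}.
\]
Let $\psi=(2\sum_{i<K}H_i,0)$, so that $\|\pa\psi\|\lesssim R^{-1/8}$ by \eqref{eq:Hsmall}. None of these constants depends on $R$. We now fix $R$ so large that $\|\pa\psi\|\leq\varepsilon$ and \eqref{eq:hyp} holds for large $t$. This completes (ii).

\paragraph{The asymptotics.}
We have $|\Phi-\bQ|\lesssim|\zeta_*|\lesssim t^{-1/2}$. On $r\leq t^{2/3}$ the $L^2$ norms of $\nabla(\Phi-\bQ)$, $\pa_t\Phi$ and $\pa\psi$ are $O(t^{\delta-1})$, by \eqref{eq:coeff}, \eqref{eq:zin} and $H_i\in\cA_1^{0,0}$.

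On $r\geq t^{2/3}$ we have $\pa\Phi=(2\pa w_*,0)+O(t^{-1/2}|\pa w_*|)$, and
\[
w_*-\sum_{i<K}H_i=\chi\wi+\sum_{i<9K}V_i-\theta_0W .
\]
The derivative of the right hand side is $O(t^{\delta-2/3})$ in $L^2$ of this region, by \eqref{eq:win}, \eqref{eq:V} and \eqref{eq:Wcore}. The same is true of $\nabla\bQ$. This proves \eqref{eq:main} for $\Phi$. The remaining statements in (iii) follow from $W\in\cA^{0,0}_{10K}$ and \eqref{eq:null}. \qed

\section{The scattering solution}\label{sec:final}

\subsection{Energy bounds for the remainder}

We look for a solution of $\cW(\zeta_*+\xi)=0$, that is, of
\begin{equation}\label{eq:xi}
\cL\xi=-\cW(\zeta_*)-\mathcal{R}(\xi,D\xi).
\end{equation}
Here $\mathcal{R}$ is the remainder in the first order Taylor expansion of $\cN$ at $(\zeta_*,D\zeta_*)$. This is a semilinear wave equation, and it is locally well posed in $H^{k+1}\times H^k$ since $k\geq2$. Let
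\[
E_n(t)=\|\xi(t)\|_{H^{n+1}}+\|\pa_t\xi(t)\|_{H^n}.
\]

\begin{prop}\label{prop:remainder}
There is $T_0$ such that for every $T>T_0$ the solution $\xi_T$ of \eqref{eq:xi} with vanishing data at $t=T$ exists on $[T_0,T]$ and satisfies
\begin{equation}\label{eq:boot}
E_k(t)\leq t^{-M}.
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{eq:boot} holds on an interval $[t_*,T]$ with $t_*\geq T_0$. The space $H^k$ is an algebra, so Proposition~\ref{prop:approx} and \eqref{eq:coeff} give
\[
\|\cL\xi\|_{H^k}\lesssim t^{-2M}+\sigma^CE_k^2\lesssim t^{1-2M}.
\]
By Proposition~\ref{prop:lin}, $\sN\lesssim t^{2-2M}$, and hence $E_0\lesssim t^{4-2M}$.

We claim that $E_n\lesssim t^{4+2n-2M}$ for $n\leq k$. Let $1\leq n\leq k$ and $f=\nabla^\alpha\xi$ with $|\alpha|=n$. The principal part of $\cJ$, including all first order terms, is $D^\mu D_\mu$. All coefficients of $\cL$ and their spatial derivatives of order at most $k$ are $O(\sigma^C)$. The commutator terms contain at most $n$ derivatives of $\xi$, of which at most one is in time. Therefore
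\[
\|D^\mu D_\mu f+B^\mu D_\mu f\|\lesssim\sigma^CE_{n-1}+t^{1-2M}.
\]
We pair this with $D_tf$. Since $|B|\leq1/t$, and $[D_t,D_i]$ is multiplication by a function which is $O(\sigma^C)$,
\[
\Big|\frac{d}{dt}\|Df\|\Big|\leq t^{-1}\|Df\|+O\big(\sigma^CE_{n-1}+t^{1-2M}\big).
\]
By induction the last term is $O(t^{3+2n-2M})$. Multiplying by $t$ and integrating from $T$ gives $\|Df\|\lesssim t^{4+2n-2M}$. The claim follows because $E_n\lesssim\sum_{|\alpha|=n}\|D\nabla^\alpha\xi\|+\sigma^CE_{n-1}$.

As $M=2k+5$ we have shown $E_k\lesssim t^{-M-1}$, with a constant independent of $t_*$ and $T$. For $T_0$ large this improves \eqref{eq:boot}, and the proposition follows by continuity.
\end{proof}

\subsection{Existence of the limit as $T$ tends to infinity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:boot}, the equation, and Rellich's theorem, there is a sequence $T\to\infty$ along which $(\xi_T,\pa_t\xi_T)$ converges in $H^k_{\mathrm{loc}}\times H^{k-1}_{\mathrm{loc}}$, locally uniformly in $t\geq T_0$. The limit $\xi$ solves \eqref{eq:xi} and satisfies \eqref{eq:boot}. By the local theory $(\xi,\pa_t\xi)$ is continuous with values in $H^{k+1}\times H^k$.

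By Lemma~\ref{lem:frame}, $\phi=\Pi(U(\zeta_*+\xi))$ is a wave map. The difference $\phi-\Phi$ is continuous in $H^{k+1}$, its time derivative is continuous in $H^k$, and both norms are $O(\sigma^Ct^{-M})$. So the regularity of $\phi$ and \eqref{eq:main} follow from Proposition~\ref{prop:approx}(iii). The map $\phi(t)$ tends to $\Pi(0)$ at spatial infinity and is uniformly close to $\bQ(t)$, so it has degree two.

Finally, any free wave $\tilde\psi$ of finite energy satisfies
\begin{equation}\label{eq:local}
\|\pa\tilde\psi(t)\|_{L^2(r\leq t^{1/4})}\to0\qquad(t\to\infty).
\end{equation}
Indeed this holds for smooth compactly supported data, where $|\pa\tilde\psi|\lesssim t^{-1/2}$, and in general by density. The energy of $\bQ(t)$ in $r\geq t^{1/4}$ tends to zero. Hence $\nabla\bQ$ and $\nabla\psi$ are asymptotically orthogonal, and \eqref{eq:main} gives the value of the energy.
\end{proof}

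\subsection{The limiting profiles}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
The function $S$ satisfies the assumptions of Theorem~\ref{thm:main}, and takes every positive value at arbitrarily large arguments. This gives (a), as well as sequences with $s_n\to0$ and with $s_n\to\infty$.

As $s\to0$, the function $sz/(z^2-1)$ converges to $1/y$ in each of the two frames $z=\pm1+sy/2$. As $s\to\infty$, it converges to $1/y$ in the frame $z=sy$, and to $-y$ in the frame $z=y/s$. In each frame $\nabla\cQ_s$ converges weakly in $L^2$. In both cases the two frames are asymptotically orthogonal, and each limit has energy $4\pi$, while $\cQ_s$ has energy $8\pi$. Expanding the square, we see that $\|\nabla(\bQ(t_n)-P_n)\|\to0$. Now use \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:false}]
If $s(t)$ has no limit, there is an open interval of values $s_*$, each of which is taken along some sequence $t_n\to\infty$. Fix such a value, suppose that \eqref{eq:res} holds, and rescale space at time $t_n$ by $\lambda(t_n)$.

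By \eqref{eq:local} the gradients of $\psi$ and $\tilde\psi$ tend weakly to zero, and so by \eqref{eq:main} that of $\phi$ tends weakly to $\nabla\cQ_{s_*}$. After passing to a subsequence, the gradient of the $j$-th term in \eqref{eq:res} tends weakly to zero unless $(\lambda_j/\lambda)^{\pm1}$ and $x_j/\lambda$ stay bounded. By the orthogonality of the parameters this happens for at most one $j$. Hence $\cQ_{s_*}=O\,\mathcal{P}_j\circ\ell+\mathrm{const}$ for some $j$, some $O\in O(3)$, and some invertible affine map $\ell$. The constant is zero, because $\cQ_{s_*}$ is onto $\mathbb{S}^2$.

Consider the spherical distance from the value of a map at infinity to its set of critical values. This number is unchanged by composition with $O$ and $\ell$. The critical points of $\cQ_s$ are $z=\pm i$, with values $\Pi(\mp is/2)$, and its value at infinity is $\Pi(0)$. So for $\cQ_s$ the distance is $2\arctan(s/2)$, which is strictly increasing in $s$. Different values of $s_*$ therefore require different indices $j$. This is impossible since $J$ is finite.
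\end{proof}

\end{document}
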